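\documentclass[12pt,a4paper,twoside]{article}
\usepackage{a4wide,amsmath,amsfonts,amssymb}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\Cp{{\C_p}}
\newcommand\BB{{\mathbb B}}
\newcommand\cM{{\cal M}}
\newcommand\cC{{\cal C}}
\newcommand\cO{{\cal O}}
\newcommand\cN{{\cal N}}
\newcommand\cP{{\cal P}}
\newcommand\cT{{\cal T}}
\newcommand\cH{{\cal H}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
\newcommand\ra{\rightarrow}
\newcommand\ol{\overline}
\newcommand\wh{\widehat}
\newcommand\hot{\mathbin{\widehat\otimes}}
\newcommand\aut{\mathrm{Aut}}
\newcommand\out{\mathrm{Out}}
\newcommand\End{\mathrm{End}}
\newcommand\Fil{\mathrm{Fil}}
\newcommand\gr{\mathrm{gr}}
\newcommand\dR{\mathrm{dR}}
\newcommand\Frac{\mathrm{Frac}\,}
\newcommand\Spec{\mathrm{Spec}\,}

\newtheorem{theorem}{Theorem}[section]
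\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{prf}[1]{\trivlist
\item[\hskip\labelsep{\it #1.\hspace*{.3em}}]}{~\hspace{\fill}~$\square$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}

\begin{document}

\title{Monodromy of hyperbolic curves: \\ extension from a single fibre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a normal, connected variety over a field which is finitely generated over $\Q$ or finite over $\Q_p$. Consider an outer action of the arithmetic fundamental group of $S$ on a profinite, or pro-$p$, hyperbolic surface group, which preserves the punctures. We prove that it is the monodromy of a family of curves over $S$ as soon as its restriction to one closed point comes from a curve. No condition is imposed on its image. Thus the monodromy criterion for extending curves, known for dense open subschemes, holds for every non-empty normal subvariety. It also follows that the pointed form of Grothendieck's anabelian Hom conjecture holds for the congruence fundamental group of every moduli stack $\cM_{g,n}$.

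The main step characterizes the Kodaira--Spencer classes of a $p$-adic curve. They are the infinitesimal symmetries of its Alexander module which shift the Hodge--Tate grading by one and converge on the whole character variety.
\end{abstract}

\section{Monodromy and existence of families of curves}

In characteristic zero, a family of hyperbolic curves over an irreducible variety can be recovered from one fibre, together with the outer action of the fundamental group of the base on the fundamental group of that fibre. This goes back to Grothendieck's theorem on abelian schemes \cite{Gr1}. Boggi \cite{Bo1} showed that a solvable quotient of the fundamental group of the fibre is enough. Our subject is the converse problem: which pairs, made of a curve and of an outer action, come from a family?

Fix a prime $p$ and integers $g,n$ with $2g-2+n>0$. For an $n$-punctured smooth curve $C$ of genus $g$ over an algebraically closed field of characteristic zero, $\Pi(C)$ denotes either its algebraic fundamental group or the maximal pro-$p$ quotient of that group. The choice is made once and for all. Let $\Pi$ be one such group. We write $\aut^c(\Pi)$ and $\out^c(\Pi)$ for its automorphisms and outer automorphisms which preserve each of the $n$ conjugacy classes of inertia subgroups.

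The base field $k$ is finitely generated over $\Q$ or finite over $\Q_p$, and $S$ is a normal, connected scheme of finite type over $k$. Homomorphisms of profinite groups are continuous. Two earlier results bear directly on the problem (see \cite{Mo} and \cite{St}):

\begin{theorem}[Mochizuki]\label{mochizuki}
Let $C_1$ and $C_2$ be hyperbolic curves over a subfield $L$ of a finitely generated extension of $\Q_p$. The $L$-isomorphisms $C_1\ra C_2$ correspond bijectively to the $G_L$-equivariant outer isomorphisms $\Pi(C_{1,\ol L})\ra\Pi(C_{2,\ol L})$.
\end{theorem}

\begin{theorem}[Stix]\label{stix}
An $n$-punctured smooth curve of genus $g$ over a dense open subscheme of $S$ extends over $S$ if its outer pro-$p$ monodromy factors through $\pi_1(S)$.
\end{theorem}

A nilpotent refinement of Theorem~\ref{stix}, and a variant for curves of compact type, are given in \S 2 of \cite{Bo1}. In all these statements, the generic fibre is known beforehand.

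\begin{definition}{\rm
A homomorphism $\rho:\pi_1(S,\xi)\ra\out^c(\Pi)$ is {\it geometric} if there are an $n$-punctured smooth curve $\cC\ra S$ of genus $g$ and an outer isomorphism $\Pi(\cC_\xi)\cong\Pi$, respecting the punctures, which carries the monodromy of $\cC$ to $\rho$.}
\end{definition}

\begin{corollary}\label{descent}
Let $\rho:\pi_1(S,\xi)\ra\out^c(\Pi)$ be a homomorphism.
\begin{enumerate}
\item If $\rho$ is geometric, the pair made of $\cC$ and of the outer isomorphism is unique up to a unique isomorphism.
\item If the pull-back of $\rho$ along a dominant, generically finite morphism is geometric, so is $\rho$.
\end{enumerate}
\end{corollary}
\begin{proof}
Over the function field $L$ of $S$, the first item is Theorem~\ref{mochizuki}. The isomorphism extends over $S$ because $S$ is normal and $\cM_{g,n}$ is separated.

In the second item, we are given a curve $C'$ over a finite Galois extension of $L$. Let $\sigma\in G_L$. Theorem~\ref{mochizuki}, applied to $C'$ and to its conjugate, shows that $\rho(\sigma)$ is induced by a unique $\sigma$-semilinear automorphism of $C'_{\ol L}$. By uniqueness, these automorphisms form a descent datum. The descended curve has rational punctures and monodromy $\rho$, and it extends over $S$ by Theorem~\ref{stix}.
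\end{proof}

We will prove that a single closed fibre can replace the generic one:

\begin{theorem}\label{main}
A homomorphism $\rho:\pi_1(S,\xi)\ra\out^c(\Pi)$ is geometric if and only if its restriction to one closed point of $S$ is geometric.
\end{theorem}

The image of $\rho$ is arbitrary. In particular, we do not assume that the geometric fundamental group of $S$ acts through limits of mapping classes. This is part of the conclusion.

\begin{corollary}\label{extension}
Let $Z\ra S$ be any $k$-morphism from a non-empty, normal, connected $k$-scheme of finite type. An $n$-punctured smooth curve of genus $g$ over $Z$ is the pull-back of such a curve over $S$ if and only if its monodromy factors through a homomorphism $\pi_1(S)\ra\out^c(\Pi)$.
\end{corollary}
\begin{proof}
Such a homomorphism is geometric at the image of any closed point of $Z$, by the second item of Corollary~\ref{descent}. Theorem~\ref{main} gives a family over $S$, and the first item identifies its pull-back with the given family. The converse is clear.
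\end{proof}

Grothendieck \cite{Gr2} predicted that the stacks $\cM_{g,n}$ are anabelian, so that morphisms to them can be read from fundamental groups. Let $\check\pi_1(\cM_{g,n})$ be the image of $\pi_1(\cM_{g,n}\otimes k)$ in $\out^c(\Pi)\times G_k$. When $\Pi$ is the full profinite group, this is the congruence fundamental group. It is then equal to $\pi_1(\cM_{g,n}\otimes k)$ whenever the congruence subgroup property holds, for instance if $g\leq 2$ (see \cite{As}, \cite{Bo2}).

\begin{corollary}\label{hom}
Let $s\in S(k)$ and $C\in\cM_{g,n}(k)$. Isomorphism classes of pointed $k$-morphisms $(S,s)\ra(\cM_{g,n},C)$ correspond bijectively to homomorphisms $\pi_1(S)\ra\check\pi_1(\cM_{g,n})$ over $G_k$ which carry the section defined by $s$ to the section defined by $C$.
\end{corollary}
\begin{proof}
Such a homomorphism is determined by its component in $\out^c(\Pi)$, which is geometric by Theorem~\ref{main}. Corollary~\ref{descent} identifies the fibre at $s$ with $C$ and gives uniqueness.
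\end{proof}

\begin{remark}{\rm
The earlier anabelian results for moduli of curves of arbitrary genus which we know concern isomorphisms between level structures, under a condition on the inertia groups at infinity (see \cite{BF}). For iterated fibrations in hyperbolic curves, see \cite{Ca}.

Theorem~\ref{main} is also a non-abelian case of the relative Fontaine--Mazur conjecture of Liu and Zhu \cite{LZ}. They proved that a local system which is de Rham at one point is de Rham everywhere, and compared this with Deligne's Principle B. Here the property which propagates from one point is that of coming from geometry. Abelian schemes were constructed from certain local systems of rank two in \cite{KYZ}, by different methods.

We do not prove that a geometric point exists. By Theorem~\ref{main}, its existence, which is a case of the section conjecture for $\cM_{g,n}$, is what separates Corollary~\ref{hom} from the unpointed Hom conjecture for $\check\pi_1(\cM_{g,n})$.}
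\end{remark}

By \cite{LZ}, the representation $\rho$ has a formal period map at the given point. The main difficulty is to show that this map lands in the Torelli locus. We will see in \S\ref{banach} that the first term by which it fails to do so converges on the $p$-adic character variety of the fibre. In \S\ref{alexander}, we show that this forces the term to be tangent to the Torelli locus. In \S\ref{family}, the resulting formal family is algebraized and its monodromy is identified with $\rho$.

\section{De Rham local systems of infinite rank}\label{banach}

Let $K$ be a finite extension of $\Q_p$, which we enlarge when convenient. A local system on a smooth, connected variety or rigid space over $K$ will be a finite dimensional $\Q_p$-representation $W$ of its profinite fundamental group. We use the following results.

\begin{enumerate}
\item[(a)] If one classical stalk of $W$ is de Rham, all of them are, with the same Hodge--Tate weights. There is then a vector bundle $D(W)$ with an integrable connection and a filtration by subbundles which satisfies Griffiths transversality. The functor $D$ is an exact tensor functor, commutes with pull-backs and is Fontaine's functor on a point (Theorem~3.9 in \cite{LZ}).
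\item[(b)] On an algebraic variety, $D(W)$ is algebraic, and its de Rham cohomology agrees over $B_\dR$ with the geometric \'etale cohomology of $W$ (Theorem~1.1 in \cite{DLLZ1}).
\item[(c)] On a proper variety, the geometric \'etale cohomology of $W$ agrees over $\Cp$ with the hypercohomology of the Higgs complex of $\gr\,D(W)$. For the cohomology of a smooth proper family, $D$ gives the Gauss--Manin connection and the Hodge filtration (\S 8 of \cite{Sch}).
\end{enumerate}

Fix a generator of $\Z_p(1)$, and hence the period $t\in B_\dR$. At a rational point, $W_\Cp:=W\otimes\Cp$ is graded by the subspaces $W^j=\gr^jD(W)\otimes t^{-j}\Cp$. The word {\it degree} refers to this grading. Galois invariant vectors have degree $0$, while $\Q_p(1)$ and the Higgs field $\gr\nabla$ have degree $-1$. Let $\Theta$ be the operator which is multiplication by $j$ on $W^j$.

\begin{definition}{\rm
A {\it Banach system} is a $\Q_p$-Banach space $W$ with an action of the fundamental group, continuous for the operator norm, and with a decreasing sequence of closed invariant subspaces. We require that the intersection of these subspaces be zero and that the quotients $W_i$ be de Rham local systems.}
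\end{definition}

For a Banach system, put $W_\Cp:=W\hot\Cp$. Expansion in a Banach basis of $\Cp$ over $\Q_p$ shows that $W_\Cp$ embeds in $\varprojlim W_{i,\Cp}$. The case $d=1$ of the next lemma belongs to geometric Sen theory (see \cite{Pa}, \cite{RC}).

\begin{lemma}\label{sen}
Let $W$ be a Banach system on a smooth rigid curve, and let $z$ be a local coordinate at a rational point $s$.
\begin{enumerate}
\item The operator $\Theta$ at $s$ preserves $W_\Cp$.
\item Let $w\in W$, and let $w_i(z)\in D(W_i)\otimes B_\dR[[z]]$ be the horizontal section whose value at $s$ is the image of $w$. Assume that, for some $d\geq 1$, every $w_i(z)$ lies in $\Fil^0$ modulo $z^d$. Then, modulo $z^{d+1}$, the section $t\,w_i(z)$ lies in $\Fil^0$ and has class $z^d\delta_i$ in $\gr^0$, where $(\delta_i)_i$ belongs to $W_\Cp$.
\end{enumerate}
In particular, for $d=1$, the Higgs field at $s$ preserves $W_\Cp$.
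\end{lemma}
\begin{proof}
Let $\mathfrak B$ be the Banach algebra of endomorphisms of $W$ which preserve the given subspaces. The first item involves only the action of $G_K$. It holds because $-\Theta$ is the operator in $\mathfrak B\hot\Cp$ which Sen \cite{Se} attaches, functorially, to a homomorphism $G_K\ra\mathfrak B^\times$.

For the second item, put $m=d+1$ and $B_j=B_\dR^+/t^j$. Pull back to the torus $|u|=1$ by $z=p^e(u-1)$. Every finite \'etale cover splits over $\Cp$ on a small disc around $s$. So, by taking $e$ large, we can make the geometric fundamental group of the torus act through operators as close to $1$ as we wish. Rescale $z$ so that $z=u-1$.

Let $\BB$ be the value of the period sheaf $\BB_\dR^+/t^m$ on the universal pro-finite-\'etale cover of the torus over $\Cp$, normed by the image of ${\mathbb A}_{\rm inf}$. Let $\cH$ be the subgroup of the geometric fundamental group which fixes the $p$-power roots of $u$. These roots are chosen equal to $1$ at the base point, and $\tilde u$ denotes their Teichm\"uller lift. Then
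$$\BB^{\cH}=A\oplus A',\qquad A=B_m\langle\tilde u^{\pm1}\rangle,$$
where $A'$ is the closed span of the $\tilde u^a$ with $a\in\Z[1/p]\smallsetminus\Z$. A generator $\gamma$ of the quotient by $\cH$ acts by $\tilde u^a\mapsto[\epsilon]^a\tilde u^a$, with $t=\log[\epsilon]$.

The two Tate--Sen estimates hold. First, for $\cH'$ open in $\cH$, there is an element of $\BB^{\cH'}$ of trace $1$ and of norm at most $p^m$. Indeed, almost purity gives an integral element modulo $t$ of trace $p$. An integral lift has trace $p+y$ with $y^m=0$, and we divide by this unit. Second, $\gamma-1$ has a bounded inverse on $A'$, because $[\epsilon]^a-1$ divides $[\epsilon]^{1/p}-1$ in $A_{\rm inf}$, and the latter is a unit of $B_m$.

The successive approximations of \S 3.2 in \cite{BC} use only these estimates and the ultrametric inequality, so they apply to cocycles with values in $(\mathfrak B\hot\BB)^\times$. They give a unit $b$ of this algebra such that, after the change of basis $b$, the cocycle of $W\hot\BB$ is trivial on $\cH$ and sends $\gamma$ to an element $Y\in\mathfrak B\hot A$ close to $1$. Then $Y\gamma-1$ is invertible on $W\hot A'$. On $W\hot A$, its $m$-th power is small, since $(\gamma-1)^m=0$ on $A$. Hence $\log(Y\gamma)$ converges there. It satisfies the Leibniz rule for $\log\gamma=t\tilde u\,\partial_{\tilde u}$. Writing $z$ for $\tilde u-1$ as well, we get
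$$\tilde u^{-1}\log(Y\gamma)=t\,\partial_z+\sum_{a\geq0}\Phi_az^a,$$
where the $\Phi_a$ are endomorphisms of $W\hot B_m$.

This operator induces $t\nabla_{\partial_z}$ on each $D(W_i)$. To see it, recall from \S\S 6--7 of \cite{Sch} that the specialization $u\mapsto\tilde u$ identifies $W_i\otimes\BB$ with $L_i\otimes_A\BB$. Here $L_i$ is the reduction modulo $t^m$ of the lattice spanned by the $t^{-j}\Fil^jD(W_i)$. The group $\cH$ fixes $L_i$, and $\gamma$ acts on it by the Taylor series $\exp(t\nabla_{u\partial_u})$. This operator is unipotent, since the Higgs field is nilpotent. Thus $L_i$ has no component in $b(W_i\otimes A')$, that is, $L_i\subset b(W_i\otimes A)$. The inclusion becomes an equality after tensoring with $A\oplus A'$, and so it is an equality.

Lift this trivialization of $L_i$ to $B_\dR^+$ and expand $w_i(z)=\sum v_az^a$ in it. By hypothesis, $v_a$ is integral for $a<d$. For such $a$, horizontality gives
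$$t(a+1)v_{a+1}\equiv-\sum_{c\leq a}\Phi_{a-c}v_c\pmod{t^m}.$$
We claim that, for $a<d$, the classes of $v_a$ modulo $t^{m-a}$, for all $i$, come from one element of $W\hot B_{m-a}$. This holds for $v_0=b(s)^{-1}w$. If it holds up to $a$, the right hand side comes from $W\hot B_{m-a}$. When $a+1<d$, its image in every $W_{i,\Cp}$ is zero, so it is divisible by $t$, and the claim holds for $a+1$. For $a=d-1$, the same formula shows that $tv_d$ is integral and that its reduction comes from $W_\Cp$. Finally, $(\delta_i)_i$ is the image of this reduction under $b(s)$.
\end{proof}

We also need a complement to (b). For lack of a reference, we include a proof.

\begin{lemma}\label{groups}
Let $W$ be a de Rham local system on a smooth, connected $K$-variety with a rational point. Over $B_\dR$, the Zariski closure $G$ of its geometric monodromy coincides with the differential Galois group $G'$ of $D(W)$.
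\end{lemma}
\begin{proof}
Let $G^{\rm ar}$ be the Zariski closure of the arithmetic monodromy. Its representations are de Rham local systems, so that $G'\subset G^{\rm ar}$ by (a). By (b) for $H^0$, the groups $G$ and $G'$ have the same invariants in these representations. As $G$ is normal in $G^{\rm ar}$, it follows that $G'\subset G$.

By Chevalley's theorem, $G'$ is the stabilizer of a line $l$ in a representation $W'$ of $G^{\rm ar}$. This line is the fibre of a rank one subconnection $\cN$ of $D(W')$. The connection $\cN$ embeds in $D(W'')$ for some irreducible subquotient $W''$ of $W'$. It is enough to find a line of $W''_\Cp$ stable under the identity component $G^\circ$. Indeed, $G^\circ$ then acts on $W''$ through a torus, by normality and irreducibility. So $G'$ acts semisimply on $W''$, and $l^{-1}$ occurs in the dual of $W''$. A decomposable tensor spanning $l\otimes l^{-1}$ is fixed by $G'$, hence by $G$. Therefore $G$ stabilizes $l$.

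To find the line, restrict to a curve which carries the same group $G^\circ$. After a finite \'etale cover, the local monodromies at infinity are unipotent, by Grothendieck's monodromy theorem. By \S 3.2 of \cite{DLLZ1}, the logarithmic version of $D$ extends $D(W'')$ to the completed curve, with nilpotent residues. The saturation $\ol\cN$ of $\cN$ has zero residues and so has degree zero. Let $j$ be maximal with $\ol\cN\subset\Fil^j$. The non-zero map $\ol\cN\ra\gr^j$ is killed by the Higgs field. It therefore gives a non-zero map $\ol\cN\otimes\wh\cO\ra W''\otimes\wh\cO$ on the pro-Kummer-\'etale site over $\Cp$.

On the universal cover for this site, $\ol\cN$ is trivial, since a line bundle of degree zero over $\Cp$ is trivialized by a pro-finite-\'etale cover \cite{He}. The global sections of $\wh\cO$ on that cover are constant, by the primitive comparison theorem for $H^0$ (Theorem~6.2.1 in \cite{DLLZ2}). The image of the map is thus spanned by a vector of $W''_\Cp$, whose line is stable under the geometric monodromy.
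\end{proof}

\section{Rigidity of the Alexander module}\label{alexander}

A smooth, proper, geometrically connected curve $X$ will be called {\it admissible} if it has genus $h\geq 7$ and is neither hyperelliptic nor trigonal. By the theorem of M.~Noether, cup product then embeds $H^1(X,\cT_X)$ in $\mathrm{Hom}(H^0(X,\Omega_X),H^1(X,\cO_X))$. By Petri's theorem, the canonical curve is cut out by quadrics. Hence the rank one elements of $H^1(X,\cT_X)$ are the Schiffer variations, and their images are the points of the canonical curve.

Let $X$ be admissible over $K$, with a rational base point. Let $\Delta$ be its geometric pro-$p$ fundamental group, and put
$$T=\Delta^{\rm ab},\qquad V=T\otimes\Q_p,\qquad\Lambda=\Z_p[[T]],\qquad H=H^1(\Delta,\Lambda),\qquad E=\End_\Lambda(H).$$
We call $H$ the Alexander module. It is the quotient of the module of cocycles $Z^1\subset\Lambda^{2h}$ by the vector $([\tau_j]-1)_j$, where the $\tau_j$ are a basis of $T$. The entries of this vector have no common factor, so $H$ and $E$ are torsion free. Inner automorphisms of $\Delta$ act on $H$ by scalars. Therefore $\out(\Delta)$ acts on the algebra $E$.

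The ring $\Lambda$ defines the rigid open polydisc of characters $\chi$ of $T$. For $r<1$ in $p^\Q$, let $\Lambda(r)$ be the algebra of the closed polydisc $|\chi(\tau_j)-1|\leq r$. The logarithm embeds $V$ in $\Lambda(r)$. Let $\fm$ be the augmentation ideal of $\Lambda$. For a finite, torsion free $\Lambda$-module $N$, put
$$N(r)=N\otimes_\Lambda\Lambda(r),\qquad N_i=(N/\fm^iN)\otimes\Q_p,\qquad\wh N=\varprojlim N_{i,\Cp}.$$
By Krull's theorem, $N(r)_\Cp\subset\wh N$. If a profinite group acts continuously on $T$ and semilinearly on $N$, its action on $N(r)$ is continuous for the operator norm. Indeed, an element close to $1$ moves the $[\tau_j]$ and the generators of $N$ only by high powers of the maximal ideal of $\Lambda$.

By the Artin--Rees lemma, the Galois modules $\Lambda_i$, $Z^1_i$, $H_i$ and $E_i$ are subquotients of tensor constructions on the truncations of the $\Q_p$-group algebra of $\Delta$. These truncations are de Rham, since they are described by the relative cohomology of powers of $X$ (Proposition~3.4 in \cite{DG}). So all the modules $\wh N$ which we consider are graded. Let $N^\gr$ be the direct sum of the homogeneous parts of $\wh N$.

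Put $F=H^0(X,\Omega_X)\otimes\Cp$. The spaces $V^0$ and $V^{-1}$ consist of the linear functions of $\ell\in H^1(X,\cO_X)\otimes\Cp$ and of $\omega\in F$, respectively. Thus
$$\wh\Lambda=\Cp[[\ell,\omega]],\qquad\Lambda^\gr=O[\omega],\quad\mbox{where }O=\Cp[[\ell]].$$
Each $N^\gr$ is a finite $\Lambda^\gr$-module with completion $\wh N$, and $E^\gr=\End(H^\gr)$.

\begin{definition}{\rm
Let $\fa$ be the Lie algebra of continuous $\Cp$-linear derivations of $\wh E$ which preserve $V_\Cp$ and preserve $E(r)_\Cp$ for every $r$. Let $\fa^j$ be its subspace of elements of degree $j$.}
\end{definition}

The group $\out(\Delta)$ normalizes $\fa$, and $\Theta\in\fa^0$ by Lemma~\ref{sen}. The algebra $\wh E$ is topologically generated by finitely many homogeneous elements, and its degrees are bounded above. Hence the degrees of any derivation are bounded above. If the degrees of $\delta\in\fa$ are also bounded below, its homogeneous components are obtained from $\delta$ by applying polynomials in $\mathrm{ad}\,\Theta$. They then belong to $\fa$.

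\begin{theorem}\label{schottky}
Restriction to $V_\Cp$ maps $\fa^{-1}$ isomorphically onto $H^1(X,\cT_X)\otimes\Cp$.
\end{theorem}

The proof uses convergence for all $r<1$. The underlying phenomenon was found by Heuer \cite{He}: the $p$-adic character variety is a non-split twist of the moduli space of Higgs line bundles.

\begin{proof}
The universal curve defines Banach systems $E(r)$ on an \'etale chart of $\cM_h$ at $X$. Their Higgs field in a direction $\mu\in H^1(X,\cT_X)$ is a derivation of degree $-1$. It lies in $\fa$ by Lemma~\ref{sen}, and it acts on $V_\Cp$ as $\mu$ by (c). Here and below, we disregard universal signs.

Conversely, let $\delta\in\fa^{-1}$. It kills the coordinates $\omega$, and acts on $\wh\Lambda$ as the vector field $\partial_{\eta\omega}$ in the $\ell$-directions, for a linear map $\eta:F\ra H^1(X,\cO_X)\otimes\Cp$. We have to show that $\eta$ lies in $H^1(X,\cT_X)\otimes\Cp$, and that $\delta=0$ if $\eta=0$.

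Let $L$ be the tautological rank one $\Lambda$-local system on $X$, whose stalk at the base point is $\Lambda$. Let $\cP$ be the formal Poincar\'e bundle on $X\times\Spec O$. Its transition functions are the exponentials of a cocycle representing $\ell$. On $X\times\Spec\Lambda^\gr$, let $\cN$ be the cokernel of $\omega:\cP\ra\cP\otimes\Omega_X$.

\begin{lemma}\label{evaluation}
We have $H^\gr=H^0(\cN)$. For $x\in X(\ol K)$ and a trivialization of $\Omega_X$ at $x$, the evaluation map $\wh H\ra\wh L_x/\omega(x)\wh L_x$ sends $H$ into the image of $L_x(r)_\Cp$, for every $r$.
\end{lemma}
\begin{proof}
The local system $L_2$ is the extension of $\Q_p$ by $V$ whose geometric class is the identity of $V$. By (c), its Higgs bundle is the extension with cocycle $\ell$ and Higgs field $\omega$. Since $L_i=\mathrm{Sym}^{i-1}L_2$, the Higgs bundle of $L_i$ is $(\cP,\omega)$ modulo $\fm^i$. Apply (c) again and pass to the limit. Then $H^\gr$ is the first hypercohomology group of $\omega:\cP\ra\cP\otimes\Omega_X$. This map is injective, which gives the first assertion.

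Let $\Delta$ act on $\Lambda\oplus Z^1$ by $\gamma(\lambda,c)=(\gamma\lambda+c(\gamma),c)$. Together with the Galois action, this defines on $X$ an extension $L'$ of the geometrically constant system $Z^1$ by $L$. Its connecting homomorphism is the projection $Z^1\ra H$. The comparison in (c) respects connecting homomorphisms. So the value at $x$ of the class of $c$ is obtained by lifting $c$ to $L'_x$ and applying the Higgs field. By (a), $L'(r)$ is a Banach system, and Lemma~\ref{sen} gives the second assertion.
\end{proof}

For a non-zero $\omega\in F$, restrict power series to the subspace of the pairs $(\ell,u\omega)$, where $u$ is a scalar variable. Let $A_r\subset\Cp[[\ell,u]]$ be the image of the local ring of $\Lambda(r)_\Cp$ at the trivial character. We regard $\omega$ as a linear form on $V_\Cp$, so that $\omega(T)$ is a compact subgroup of $\Cp$.

\begin{lemma}\label{kummer}
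Let $c\in\Cp$ and let $\psi\in O$ be non-zero. If $\psi(\ell)e^{cu}$ belongs to $\Frac A_r$ for every $r$, then $c\in\omega(T)$.
\end{lemma}
\begin{proof}
The ring $A_r$ is noetherian and local, with completion $\Cp[[\ell,u]]$. By faithful flatness, $\psi e^{cu}\in A_r$. The derivatives in $\ell$ are invariant vector fields on the character group, so they preserve $A_r$. Differentiate until $\psi(0)\neq0$, and then set $\ell=0$. This shows that, for every $r$, the series $e^{cu}$ is the pull-back by $u\mapsto\exp(u\omega)$ of a fraction of elements of $\Lambda(r)_\Cp$ whose denominator is non-zero at the trivial character.

Choose a disc $|u|\leq\varepsilon$ on which $e^{cu}$ and the $e^{\omega(\tau_j)u}$ converge and are congruent to $1$ modulo $p$. Let $R$ be its affinoid algebra. For a power $q$ of $p$, let $R_q\subset\Cp[[u]]$ be the finite $R$-algebra generated by the $e^{\omega(\tau_j)u/q}$. These functions differ from $1$ by elements of supremum norm less than $1$. They therefore define a homomorphism $\Lambda(r)_\Cp\ra R_q$ for $r$ close to $1$. It follows that $e^{cu/q}\in\Frac R_q$.

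By Kummer theory over $\Frac R$, there is $\tau\in T$ such that $e^{(c-\omega(\tau))u/q}\in\Frac R$. This element is a root of a unit of norm one of the normal ring $R$. So it lies in $R$ and has norm one. Its linear coefficient gives $|c-\omega(\tau)|\leq|q|/\varepsilon$. Let $q$ grow and use the compactness of $\omega(T)$.
\end{proof}

For $x\in X(\ol K)$, a path from the base point gives a basis $\tau_x$ of $L_x$. An open subgroup of $G_K$ acts on it by $\sigma\tau_x=[\kappa_x(\sigma)]\tau_x$, where $\kappa_x$ is the Kummer cocycle of $x$ in the Jacobian $J$. The stalk $L_{2,x}$ is Hodge--Tate, so $\kappa_x(\sigma)=(\sigma-1)\beta_x$ for some $\beta_x\in V_\Cp$. Then
$$e_x:=\exp(-\beta_x)\tau_x$$
is a Galois invariant basis of $\wh L_x$. In particular, it has degree zero.

Let $\cal Z$ be the variety of triples $(\omega,x,y)$, where $\omega$ is a regular differential with simple zeros and $x,y$ are two distinct zeros of $\omega$. As $X$ is not hyperelliptic, $\cal Z$ is open in a vector bundle over the complement of the diagonal in $X\times X$. It is thus smooth and irreducible.

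\begin{lemma}\label{dense}
The triples with $\omega(\beta_x-\beta_y)\notin\omega(T)$ are Zariski dense in ${\cal Z}(\ol K)$.
\end{lemma}
\begin{proof}
Let $V_0=V\cap V^0$, which is a subrepresentation of $V$ concentrated in degree zero. Consider the $\omega\in F$ whose kernel in $V$ is exactly $V_0$. They form an open set, because the unit sphere of $V/V_0$ is compact. This set is not empty. Indeed, the values on $V$ of a basis of $F$ lie in a finitely generated extension of $\Q_p$, and we can combine the basis with coefficients which are linearly independent over that field.

Let $(\omega,x,y)$ be defined over a finite extension $K'$ of $K$, with $\omega$ in this open set. Suppose that $\omega(\beta_x-\beta_y)\in\omega(T)$. After a change of the path $\tau_x$, we may assume that $\omega(\beta_x-\beta_y)=0$. The form $\omega:V_\Cp\ra\Cp(1)$ is Galois equivariant. Hence $\omega$ kills the cocycle $\kappa_x-\kappa_y$, which then has values in $V_0$.

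By Example~3.11 in \cite{BK}, the class of this cocycle is the Bloch--Kato exponential of $\log(x-y)\in\mathrm{Lie}\,J$. The representations $V$ and $V/V_0$ have the same tangent space. So $\log(x-y)$ lies in the kernel of the exponential of $V/V_0$ over $K'$. This kernel is a quotient of $D_{\rm cris}(V/V_0)^{\varphi=1}$ (Corollary~3.8.4 in \cite{BK}), so its dimension over $\Q_p$ is at most $2h$. The kernels increase with $K'$. Their union is therefore a finite dimensional $\Q_p$-subspace of $\mathrm{Lie}\,J\otimes\ol K$.

This subspace is closed. It does not contain the values of $\log(x-y)$ on any non-empty open subset of $X(\ol K)^2$, since a non-constant analytic function takes all the values in some disc of $\ol K$. The projection ${\cal Z}\ra X\times X$ is open. Hence the required triples contain a non-empty $p$-adically open subset of ${\cal Z}(\ol K)$.
\end{proof}

Let us return to $\delta$. Over ${\cal Z}\times\Spec O$, Lemma~\ref{evaluation} shows that $H^\gr$ is a vector bundle with a direct summand of rank one for each of the zeros $x,y$. Let $\epsilon_x,\epsilon_y$ be the corresponding projectors. As $\cal Z$ is \'etale over $F$, the derivation $\delta$ extends there and is linear over the functions on $\cal Z$. We claim that
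$$\epsilon_y\,\delta(\epsilon_x)=0.\eqno(\ast)$$

It is enough to check this at a triple as in Lemma~\ref{dense}. Restrict to the subspace of the pairs $(\ell,u\omega)$. By Lemma~\ref{evaluation}, evaluation at the zeros $x'$ of $\omega$ defines a map
$$H\otimes_\Lambda\Frac A_r\longrightarrow\bigoplus_{x'}(\Frac A_r)\,\tau_{x'}.$$
It is an isomorphism, since it becomes one over $\Frac\Cp[[\ell,u]]$. The algebra $E\otimes\Frac A_r$ is the full matrix algebra in this basis, and $\delta$ preserves it because $\delta\in\fa$. By the Leibniz rule, $\epsilon_y\delta(\epsilon_x)=\epsilon_y\delta(\epsilon_x)\epsilon_x$. This operator thus has a single matrix entry. It sends $\tau_x$ to $f\tau_y$, where $f\in\Frac A_r$ for every $r$.

On the other hand, the operator has degree $-1$. So it sends $e_x$ to $u\phi(\ell)e_y$ for some $\phi\in O$. Comparing the two bases, we find
$$f=u\,\phi(\ell)\exp(\beta_x-\beta_y)=u\,\psi(\ell)\,e^{cu},\qquad c=\omega(\beta_x-\beta_y),$$
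where $\psi$ is $\phi$ times a unit of $O$. As $c\notin\omega(T)$, Lemma~\ref{kummer} gives $\phi=0$. This proves $(\ast)$.

Let $P$ be the projective space of lines in $F$, and let $\Sigma\subset X\times P$ be defined by $\omega(x)=0$. The projection $\pi:\Sigma\ra P$ is finite and flat. The sheaf $\cN$ defines a line bundle on $\Sigma_O:=\Sigma\times\Spec O$, and $E^\gr$ defines the sheaf of endomorphisms of $\pi_*\cN$ on $P_O$.

The identity $(\ast)$ holds for all ordered pairs of zeros. With the Leibniz rule, it shows that $\delta$ kills all the projectors. So $\delta$ kills the subalgebra $\pi_*\cO_\Sigma$ generically, and hence everywhere.

Linear derivations of a matrix algebra are inner. Thus, locally on $P_O$, we have $\delta=[\nabla,\cdot\,]$, where $\nabla:\pi_*\cN\ra\pi_*\cN(1)$ satisfies the Leibniz rule for $\partial_{\eta\omega}$. The operator $\nabla$ is unique up to a section of $\cO(1)$. It can be chosen globally, since $H^1(P,\cO(1))=0$. It commutes with $\pi_*\cO_\Sigma$, so it is a connection on the line bundle $\cN$ along $\partial_{\eta\omega}$. The transition functions of $\cN$ depend on $\ell$ only through those of $\cP$. The existence of $\nabla$ therefore implies that the class $\eta\omega\in H^1(\Sigma,\cO(1))$ is zero.

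Now $\Sigma$ is a projective bundle over $X$. The direct image of $\cO(1)$ on $X$ is the bundle $Q$ in the sequence
$$0\ra\cT_X\ra F^*\otimes\cO_X\ra Q\ra0,$$
and the higher direct images vanish. The class $\eta\omega$ is the image of $\eta\in F^*\otimes H^1(\cO_X)$ in $H^1(Q)$. Hence $\eta$ comes from $H^1(\cT_X)$.

Finally, suppose that $\eta=0$. Then $\nabla$ is multiplication by a section of $\cO(1)$ on $\Sigma_O$. By Noether's theorem and the same sequence, $H^0(Q)=F^*$. So this section comes from $P_O$, and $\delta=0$.
\end{proof}

\begin{corollary}\label{torelli}
\begin{enumerate}
\item The space $\fa^1$ acts trivially on $V_\Cp$.
\item The elements $\alpha\in\out(\Delta)$ which act on every $E_{i,\Cp}$ with degrees $\geq0$ form a group. The degree zero part $\alpha_0$ of such an element preserves the canonical curve in ${\mathbb P}(V^{-1})$. This defines a homomorphism to $\aut(X_\Cp)$, which sends the outer automorphism induced by an automorphism of $X_\Cp$ to that automorphism.
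\end{enumerate}
\end{corollary}
\begin{proof}
Let $\delta\in\fa^1$, and let $\mu\in\fa^{-1}$ be a Schiffer variation. The element $[\delta,\mu]\in\fa^0$ normalizes $\fa^{-1}$. By Theorem~\ref{schottky} and Petri's theorem, the vector field which it defines on ${\mathbb P}(V^{-1})$ is tangent to the canonical curve. That curve has no non-zero vector fields and spans the space, so $[\delta,\mu]$ is a scalar on $V^{-1}$. But there it equals $-\mu\delta$, which has rank at most one. Thus $\mu\delta=0$ on $V^{-1}$. The Schiffer variations have no common kernel in $V^0$, which proves the first item.

In the second item, the inverse of $\alpha$ on $E_i$ is a polynomial in $\alpha$, so we do get a group. For $\mu\in\fa^{-1}$, the element $\alpha\mu\alpha^{-1}$ of $\fa$ has degrees $\geq-1$. Its component $\alpha_0\mu\alpha_0^{-1}$ of degree $-1$ therefore lies in $\fa^{-1}$. So $\alpha_0$ normalizes $H^1(X,\cT_X)\otimes\Cp$ and permutes the images of its rank one elements.
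\end{proof}

\section{Extending a curve to a family}\label{family}

\begin{prf}{Proof of Theorem~\ref{main}}
Let $\rho$ be geometric at the closed point $s$. By Corollary~\ref{descent}, we may replace $(S,s)$ by any pointed variety which is dominant and generically finite over it. After a resolution of singularities and a finite extension of $k$, the variety $S$ is smooth and $s$ is rational. Let $C$ be the curve at $s$, and identify $\Pi$ with $\Pi(C_{\ol k})$. We first treat the case where $k=K$ is finite over $\Q_p$. Let $(M,m)$ be a smooth, connected, pointed variety, \'etale over $\cM_{g,n}$, with $m$ corresponding to $C$.

As in Parshin's trick, we replace $C$ by completed covers. For an open characteristic subgroup $U$ of $\Pi$, let $G_U=\Pi/U$ and let $X_U$ be the smooth completion of the corresponding cover of $C_{\ol K}$. We consider only subgroups $U$ so small that $X_U$ has genus at least $7$, the cover ramifies over every puncture, and $G_U$ has a subgroup which cannot be generated by three elements.

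Any curve of that genus with a faithful action of $G_U$ is admissible. Otherwise it would have a unique pencil of minimal degree, equal to $2$ or $3$. Then $G_U$ would be an extension of a finite subgroup of $\mathrm{PGL}_2$ by a group of order at most $3$, and all its subgroups would have three generators.

Let $\Delta_U$, $V_U$, $E_U$ be the objects attached to $X_U$ in \S\ref{alexander}. The profinite group $\Gamma_U=\aut^c(\Pi)/\mathrm{Inn}(U)$ is an extension of $\out^c(\Pi)$ by $G_U$, and it maps to $\out(\Delta_U)$. Choose an open normal subgroup $\Gamma_U'$ which meets $G_U$ trivially. It commutes with $G_U$, and we can regard it as an open subgroup of $\out^c(\Pi)$. Its inverse images define pointed finite \'etale covers $S_U\ra S$ and $M_U\ra M$, with representations
$$\pi_1(S_U)\ra\out(\Delta_U),\qquad\pi_1(M_U)\ra\out(\Delta_U).$$
The second one is the monodromy of the family of completed $G_U$-covers of the universal curve. The two representations agree on the Galois group of the base point. By (a), the modules $E_{U,i}$ then define filtered connections $D^S_{U,i}$ on $S_U$ and $D^M_{U,i}$ on $M_U$, with the same fibre at the base points.

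Let $\wh S$ and $\wh M$ be the formal completions over $\ol K$ at the base points. They do not change when we pass to $S_U$ and $M_U$.

\begin{lemma}\label{formal}
There is a pointed morphism $f:\wh S\ra\wh M$ such that, for all $U$ and $i$, the horizontal isomorphism $\iota:D^S_{U,i}\ra f^*D^M_{U,i}$ which is the identity at $s$ preserves the filtrations.
\end{lemma}
\begin{proof}
Fix $U$, and let $M'$ be an \'etale chart at $X_U$ of the moduli stack of proper curves. We first construct a morphism $f_U:\wh S\ra\wh M'$ with the analogous property. Let $I$ be the ideal of $s$. Suppose that we have a pointed morphism $f'$ for which $\iota$ preserves the filtrations modulo $I^d$, for all $i$. For $d=1$, any $f'$ will do. After truncation, we may assume that $f'$ is polynomial in local coordinates, and hence convergent near $s$.

Let $v$ be a rational tangent vector at $s$, and restrict to an analytic disc with tangent $v$. On this disc, we have two representations $\rho_1,\rho_2$ in $\out(\Delta_U)$, coming from $S_U$ and from $M'$. Let $W$ be the Banach algebra of endomorphisms of $E_U(r)$ which preserve the $\fm$-adic filtration. Let the fundamental group act on it by $b\mapsto\rho_2(\gamma)b\rho_1(\gamma)^{-1}$. This is a Banach system, and the horizontal section through $w=1$ is $\iota$.

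By Lemma~\ref{sen}, the failure of $\iota$ to preserve the filtrations at order $d$ is an endomorphism $\delta(v)$ of degree $-1$ which preserves every $E_U(r)_\Cp$. It is a derivation, because $\iota$ is multiplicative. It preserves $V_{U,\Cp}$, because $V_U\ra E_{U,i}$ is a morphism of local systems. Thus $\delta(v)\in\fa^{-1}$.

The map $v\mapsto\delta(v)$ is a homogeneous polynomial of degree $d$. By Theorem~\ref{schottky}, its restriction to $V_U$ is an element $\mu$ of $H^1(X_U,\cT_{X_U})\otimes I^d/I^{d+1}$. The differential of the period map of $M'$ is given by cup product. So, after correcting $f'$ by $\mu$, we may assume that $\delta(v)$ is zero on $V_U$. The new $\delta(v)$ again lies in $\fa^{-1}$. It is therefore zero, by the injectivity in Theorem~\ref{schottky}. Hence $\iota$ now preserves the filtrations modulo $I^{d+1}$, and $f_U$ is obtained in the limit.

By Noether's theorem, the period map of $M'$ is an immersion. So $f_U$ is already determined by the condition on $V_U$. As $G_U$ acts on the local system $V_U$ over $S_U$, it follows that $f_U$ lands in the fixed locus of $G_U$ in $\wh M'$. This locus parametrizes the deformations of the quotient curve with its branch points, so it is $\wh M$.

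Finally, for $U'\subset U$, the local system $V_U$ is formed by the coinvariants of $U/U'$ in $V_{U'}$. This holds over a finite \'etale cover of $S$ and over one of $M$. Hence $f_{U'}$ satisfies the condition which determines $f_U$, and the two morphisms coincide.
\end{proof}

The next step uses Ax's method \cite{Ax}, in the form given to it for principal connections in \cite{BCFN}.

\begin{lemma}\label{algebraic}
The morphism $f$ comes from a morphism to $M$ defined on an \'etale neighbourhood of $s$.
\end{lemma}
\begin{proof}
Fix $U$, replace $S$ and $M$ by $S_U$ and $M_U$, and work over $\ol K$. Let $Y\subset S\times M$ be the Zariski closure of the graph of $f$. If $\dim Y=\dim S$, the coordinates of $f$ are algebraic power series. They then lie in the henselization of $S$ at $s$, as required. Assume that $\dim Y>\dim S$.

Fix $i$, and consider the product of the frame bundles of $D^S_{U,i}$ and $D^M_{U,i}$. It carries the matrix valued connection form $\varpi=(\varpi_1,\varpi_2)$, which satisfies $d\varpi=-\varpi\wedge\varpi$. Two horizontal frames which correspond under $\iota$ give a lift of the graph of $f$. Let $Z$ be the Zariski closure of this lift. It dominates $Y$. At each of its points, the two filtrations have the same expression in the two frames.

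Let $\cal F$ be the fraction field of the ring of $\wh S$, so that $\ol K(S)\subset\ol K(Z)\subset{\cal F}$. The partial derivatives $\partial$ with respect to algebraic local coordinates of $S$ act on $\cal F$. They preserve $\ol K(S)$, and their common field of constants is $\ol K$. The frames are horizontal, so the contraction of $\varpi$ with $\partial$ is zero. By Cartan's formula, so is the Lie derivative of $\varpi$ along $\partial$.

Consequently, the space of $\cal F$-linear relations between the entries of $\varpi$ in $\Omega^1_{{\cal F}/\ol K(S)}$ is stable under all the $\partial$. It is thus spanned by constant relations. In other words, there is a $\ol K$-subspace $\fh$ of pairs of matrices such that $\varpi$ maps the relative tangent space of $Z\ra S$ onto $\fh$, at a general point. The structure equation shows that $\fh$ is a Lie algebra.

As $\ol K$ is uncountable, we can choose a point of $S$ which is general for all $i$ at once. Let $Y_0\subset M$ be a smooth, dense open subset of a component of the fibre of $Y$ over that point. It has positive dimension. For each $i$, it is dominated by a smooth, connected open subset $Z_0$ of the fibre of $Z$, on which $\varpi$ maps every tangent space onto $\fh$.

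Let $\fn_i$ be the Lie algebra of the differential Galois group of $D^M_{U,i}$ on $Y_0$. Over $Z_0$, the sum of the two connections has differential Galois Lie algebra $0\oplus\fn_i$, and its connection matrix has values in $\fh$. So $0\oplus\fn_i$ lies in the algebraic hull of $\fh$. A linear Lie algebra has the same derived algebra as its algebraic hull. Therefore $0\oplus[\fn_i,\fn_i]\subset\fh$.

For $a\in[\fn_i,\fn_i]$, choose a tangent vector $v$ of $Z_0$ with $\varpi(v)=(0,a)$. Along $v$, the point of $S$ and the first frame are constant to first order. The same is then true of the expression of the second filtration in the second frame. Griffiths transversality now gives
$$[\fn_i,\fn_i]\subset\Fil^{-1}\quad\mbox{for all }i.\eqno(\ast\ast)$$

Take a point of $Y_0$, rational after an extension of $K$, and apply \S\ref{alexander} to the admissible curve above it. For $\gamma$ in the geometric fundamental group of $Y_0$, define $\log\gamma=q^{-1}\log\gamma^q$ on each $E(r)$, with $q$ sufficiently divisible. This is an element of $\fa$. By Lemma~\ref{groups}, by $(\ast\ast)$ and by the constancy of the weights in (a), all brackets $[\log\gamma,\log\gamma']$ have degrees $\geq-1$. Their components of degree $1$ thus lie in $\fa^1$, and act trivially on $V_\Cp$ by Corollary~\ref{torelli}.

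Let $\fn$ be the Lie algebra of the Zariski closure of the geometric monodromy of $Y_0$ on $V$. It is semisimple (Corollaire~4.2.9 in \cite{De}), so it is spanned by the above brackets. Hence $\fn$ has no part of degree $1$. By the Killing form, it has no part of degree $-1$ either.

After an embedding of $\ol K$ in $\C$, Lemma~\ref{groups} shows that the algebraic monodromy Lie algebra of the family of Jacobians over $Y_0$ has Hodge type $(0,0)$. Its real monodromy group is then compact, and its integral monodromy is finite. By \cite{Gr1} and Torelli's theorem, the family of completed covers over $Y_0$ is isotrivial. This is impossible, since $Y_0$ has positive dimension and $M_U$ is quasi-finite over the moduli stack of proper curves.
\end{proof}

Replace $S$ by the \'etale neighbourhood given by Lemma~\ref{algebraic}, and enlarge $K$. We now have a family of curves over $S$ with fibre $C$. Let $\rho_2:\pi_1(S)\ra\out^c(\Pi)$ be its monodromy, and put $\rho_1=\rho$. By Corollary~\ref{descent}, the $p$-adic case of the theorem follows from:

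\begin{lemma}\label{equal}
The homomorphisms $\rho_1$ and $\rho_2$ agree on an open subgroup of $\pi_1(S)$.
\end{lemma}
\begin{proof}
Fix $U$ and $i$. Let $\Gamma$ be the group of triples $(\gamma,a_1,a_2)$, where $\gamma\in\pi_1(S)$ and $a_j\in\Gamma_U$ lifts $\rho_j(\gamma)$. It acts on $\End(E_{U,i})$ by $b\mapsto a_2ba_1^{-1}$. The triples with $a_1,a_2\in\Gamma_U'$ form an open normal subgroup $\Gamma'$, which is the fundamental group of a Galois \'etale cover $S'$ of $S$.

The element $1$ is fixed by the Galois group of the base point of $S'$. So the span $W$ of its orbit under $\Gamma'$ is the span of its geometric orbit. By Lemma~\ref{groups}, $D(W)$ is the smallest subconnection whose fibre contains $1$. The algebraic linear forms which annihilate the horizontal section $\iota$ are stable under the connection. By Lemma~\ref{formal}, they include those which vanish on $\Fil^0$. Hence $D(W)\subset\Fil^0$, and $W$ has degrees $\geq0$.

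For $a\in\Gamma$, the local system $aW$ is the pull-back of $W$ by a deck transformation of $S'$. By (a), it has the same degrees. Thus $a_2a_1^{-1}$ acts on $E_{U,i}$ with degrees $\geq0$, for every triple in $\Gamma$.

Let $\gamma\in\pi_1(S)$, and let $\alpha\in\aut^c(\Pi)$ lift $\rho_2(\gamma)\rho_1(\gamma)^{-1}$. We have just shown that the second item of Corollary~\ref{torelli} applies to $\alpha$, for every $U$. It gives an automorphism of $X_U$ over $\Cp$ which normalizes $G_U$ and acts on $G_U$ as $\alpha$ does. This automorphism descends to $X_U/G_U$ and preserves the branch locus. So there is an automorphism of $C_\Cp$ which induces the same outer automorphism of $G_U$ as $\alpha$.

The group $\aut(C_\Cp)$ is finite, so one automorphism works for a cofinal sequence of subgroups $U$. Hence $\rho_2(\gamma)\rho_1(\gamma)^{-1}$ lies in the finite image of $\aut(C_\Cp)$ in $\out(\Pi)$. The fibres of the map $\gamma\mapsto\rho_2(\gamma)\rho_1(\gamma)^{-1}$ are the cosets of the closed subgroup on which $\rho_1=\rho_2$. That subgroup is therefore open.
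\end{proof}

It remains to treat a field $k$ finitely generated over $\Q$. Embed it in a finite extension $K$ of $\Q_p$. The case already proved gives a family over $S_K$, with fibre $C_K$, whose monodromy is the pull-back of $\rho$. The schemes $S_{\ol k}$ and $S_{\ol K}$ have the same fundamental group. So, after replacing $S$ by a finite \'etale cover, we may assume that the family is given by a morphism $f:S_{\ol K}\ra M_{\ol K}$. Here $M$ is a fine moduli scheme of curves with level structure, and $f(s)\in M(\ol k)$.

Identify $\ol K$ with $\C$. A morphism from $S_\C$ to $M_\C$ is determined by its value at $s$ and by the induced homomorphism of topological fundamental groups, since Teichm\"uller space is a bounded domain (see \cite{BN}). There are countably many such homomorphisms. So the orbit of $f$ under $\aut(\ol K/\ol k)$ is countable. As $\ol K$ has uncountable transcendence degree over $\ol k$, the morphism $f$ is defined over $\ol k$.

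The family and the identification of its fibre with $C$ are then defined over a finite extension $k'$ of $k$. Its monodromy agrees with $\rho$ on the geometric fundamental group and on the section defined by $s$. These generate $\pi_1(S_{k'})$. By Corollary~\ref{descent}, the homomorphism $\rho$ is geometric.
\end{prf}

\begin{thebibliography}{DLLZ2}

\bibitem[As]{As} M. Asada. {\it The faithfulness of the monodromy representations associated with certain families of algebraic curves}. J. Pure Appl. Algebra {\bf 159} (2001), 123--147.

\bibitem[Ax]{Ax} J. Ax. {\it On Schanuel's conjectures}. Ann. of Math. {\bf 93} (1971), 252--268.

\bibitem[BC]{BC} L. Berger, P. Colmez. {\it Familles de repr\'esentations de de Rham et monodromie $p$-adique}. Ast\'erisque {\bf 319} (2008), 303--337.

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo. {\it A differential approach to Ax--Schanuel, I}. arXiv:2102.03384.

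\bibitem[BK]{BK} S. Bloch, K. Kato. {\it $L$-functions and Tamagawa numbers of motives}. The Grothendieck Festschrift, Vol.~I, Birkh\"auser (1990), 333--400.

\bibitem[Bo1]{Bo1} M. Boggi. {\it Monodromy of stable curves of compact type: rigidity and extension}. arXiv, April 2006.

\bibitem[Bo2]{Bo2} M. Boggi. {\it The congruence subgroup property for the hyperelliptic modular group: the open surface case}. Hiroshima Math. J. {\bf 39} (2009), 351--362.

\bibitem[BF]{BF} M. Boggi, L. Funar. {\it Automorphisms of procongruence curve and pants complexes}. arXiv:2004.04135.

\bibitem[BN]{BN} A. Borel, R. Narasimhan. {\it Uniqueness conditions for certain holomorphic mappings}. Invent. Math. {\bf 2} (1967), 247--255.

\bibitem[Ca]{Ca} M. Carlson. {\it Elementary anabelian varieties are anabelian}. arXiv:2604.24898.

\bibitem[De]{De} P. Deligne. {\it Th\'eorie de Hodge, II}. Publ. Math. IH\'ES {\bf 40} (1971), 5--57.

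\bibitem[DG]{DG} P. Deligne, A. Goncharov. {\it Groupes fondamentaux motiviques de Tate mixte}. Ann. Sci. \'Ecole Norm. Sup. {\bf 38} (2005), 1--56.

\bibitem[DLLZ1]{DLLZ1} H. Diao, K.-W. Lan, R. Liu, X. Zhu. {\it Logarithmic Riemann--Hilbert correspondences for rigid varieties}. J. Amer. Math. Soc. {\bf 36} (2023), 483--562.

\bibitem[DLLZ2]{DLLZ2} H. Diao, K.-W. Lan, R. Liu, X. Zhu. {\it Logarithmic adic spaces: some foundational results}. In: $p$-adic Hodge theory, singular varieties, and non-abelian aspects, Springer (2023).

\bibitem[Gr1]{Gr1} A. Grothendieck. {\it Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}. Invent. Math. {\bf 2} (1966), 59--78.

\bibitem[Gr2]{Gr2} A. Grothendieck. {\it Brief an G. Faltings}. In: Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. {\bf 242} (1997), 49--58.

\bibitem[He]{He} B. Heuer. {\it A geometric $p$-adic Simpson correspondence in rank one}. Compos. Math. {\bf 160} (2024). arXiv:2207.13657.

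\bibitem[KYZ]{KYZ} R. Krishnamoorthy, J. Yang, K. Zuo. {\it Constructing abelian varieties from rank $2$ Galois representations}. Compos. Math. {\bf 160} (2024).

\bibitem[LZ]{LZ} R. Liu, X. Zhu. {\it Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}. Invent. Math. {\bf 207} (2017), 291--343.

\bibitem[Mo]{Mo} S. Mochizuki. {\it The local pro-$p$ anabelian geometry of curves}. Invent. Math. {\bf 138} (1999), 319--423.

\bibitem[Pa]{Pa} L. Pan. {\it On locally analytic vectors of the completed cohomology of modular curves}. Forum Math. Pi {\bf 10} (2022), e7.

\bibitem[RC]{RC} J. E. Rodr\'\i guez Camargo. {\it Geometric Sen theory over rigid analytic spaces}. J. Eur. Math. Soc. {\bf 28} (2026), 3385--3451.

\bibitem[Sch]{Sch} P. Scholze. {\it $p$-adic Hodge theory for rigid-analytic varieties}. Forum Math. Pi {\bf 1} (2013), e1; corrigendum, {\bf 4} (2016), e6.

\bibitem[Se]{Se} S. Sen. {\it An infinite dimensional Hodge--Tate theory}. Bull. Soc. Math. France {\bf 121} (1993), 13--34.

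\bibitem[St]{St} J. Stix. {\it A monodromy criterion for extending curves}. Int. Math. Res. Not. (2005), no.~29, 1787--1802.

\end{thebibliography}

\end{document}
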